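# Spencer's conjecture for elliptic systems is true on a dense open set and false in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spencer conjectured that the Spencer sequence of a formally integrable elliptic linear system with smooth coefficients is exact. In particular, every formally solvable system of this kind would be locally solvable. We prove that for every such system the conjecture holds, in all degrees, on a dense open set. On that set every finite jet of a formal solution is the jet of an actual solution. We also disprove the conjecture as stated. In every dimension at least four there are counterexamples with constant principal symbol, and they can fail on a set of positive measure.

## 1. Introduction

The formal theory of differential equations studies an equation through its Taylor series solutions. In the formulation of Khavkine and Schreiber [KS], which extends Marvan's, a formally integrable equation is a coalgebra over the jet comonad, and an actual solution is a coalgebra morphism out of the base manifold. As they stress, formal solutions need not come from actual ones, because of Lewy's example [L]. In the analytic category the Cartan–Kähler theorem closes this gap. Spencer's conjecture says that, for linear systems, ellipticity closes it in the smooth category.

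Let $P$ be a linear differential operator of order $m\ge1$, with smooth coefficients, between vector bundles on an $n$-manifold $X$. Let $J_k$ be the bundle of $k$-jets of the unknown $u$. For $k\ge m$, let $R_k\subset J_k$ be defined by $j_{k-m}(Pu)=0$.

- $P$ is *formally integrable* if all $R_k$ are vector bundles and all projections $R_{k+1}\to R_k$ are onto.
- $P$ is *elliptic* if its principal symbol $p(x,\xi)$ is injective for real $\xi\neq0$.
- The equation $Pu=f$ is *formally solvable* if it has a formal power series solution at every point.

The Spencer complex is the complex of sheaves of smooth sections
$$R_d\xrightarrow{D}T^*\otimes R_{d-1}\xrightarrow{D}\cdots\xrightarrow{D}\Lambda^nT^*\otimes R_{d-n}\to0,\qquad (Du)_\alpha=\sum_i dx_i\wedge(\partial_iu_\alpha-u_{\alpha+e_i}).\tag{1}$$
We use three standard facts about formally integrable operators ([Q], [Sp], [BCG, Ch. X]).

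**(S1)** For large $d$, the cohomology sheaves $\mathcal H^j$ of (1) do not depend on $d$. The stalk $\mathcal H^1_x$ vanishes if and only if every formally solvable equation $Pu=f$ near $x$, with $f$ smooth, has a smooth solution near $x$.

**(S2)** With $J$ in place of $R$, the complex (1) is exact in positive degrees.

**(S3)** For large $d$ there is a chain map from (1) to the second Spencer complex $C^\bullet$. It consists of vector bundle maps and induces an isomorphism on cohomology sheaves. If $P$ is elliptic, then $C^\bullet$ is an elliptic complex of first-order operators.

**Spencer's conjecture** [Sp]. *If $P$ is formally integrable and elliptic, then $\mathcal H^j=0$ for all $j\ge1$.*

**Previous results.** The conjecture is classical for determined systems and for systems of finite type. It is also known:

- for constant coefficients (Ehrenpreis, Malgrange, Palamodov; see [H, §7.6]);
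- for analytic coefficients [Sp];
- for elliptic involutive systems of vector fields (Newlander–Nirenberg; see [N]);
- under estimates that make the $D$-Neumann problem solvable, such as Singer's $\delta$-estimate (MacKichan [MK]) or coerciveness (Sweeney [Sw]).

For general smooth coefficients, exactness is known at the level of formal power series; see [ST]. The examples of non-solvability in [L] and [Na] are not elliptic. To my knowledge, neither a counterexample nor an existence theorem for all smooth elliptic systems was known.

**Theorem A.** *Let $P$ be formally integrable and elliptic, with smooth coefficients. There is a dense open set $X_0\subset X$ such that at every $x\in X_0$:*

1. *$\mathcal H^j_x=0$ for all $j\ge1$;*
2. *every formally solvable equation $Pu=f$ near $x$, with $f$ smooth, has a smooth solution near $x$;*
3. *for every $k\ge m$, every element of $R_k(x)$ is the $k$-jet of a smooth local solution of $Pu=0$.*

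No condition is imposed on the complex characteristics or on the lower-order terms. It follows that the conjecture holds everywhere for any system whose local automorphisms act transitively on $X$.

**Theorem B.** *Let $n\ge4$, and let $\Gamma\subset\mathbb R^2$ be nonempty, closed and nowhere dense. There are a formally integrable elliptic operator $P$ on $\mathbb R^n$, with smooth coefficients and constant principal symbol, and a smooth $f$, with the following property. The equation $Pu=f$ is formally solvable, but has no distribution solution on any open set meeting $\Gamma\times\mathbb R^{n-2}$.*

*There is also an operator of the same kind for which conclusion 3 of Theorem A fails at every point of $\Gamma\times\mathbb R^{n-2}$.*

Thus Spencer's conjecture is false, and "dense open" in Theorem A cannot be improved to "of full measure". We do not decide whether exceptional points occur when $n\le3$, and we do not treat nonlinear systems.

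**Method.** Theorem A follows from a Carleman-type estimate for a complex dual to (1), proved by blowing up at points of phase space. All translates and dilates of the system lie in a compact family (§2). On a dense open set they vary so slowly that every blow-up limit has constant coefficients (§3). The limits satisfy a Liouville theorem (§4). The norms we use extend to modules those in Treves's inequality for a single polynomial [T].

Theorem B is proved in §7, which is independent of §§2–6 apart from notation. It places rescaled copies of a Pliś-type operator in the high Taylor coefficients of a holomorphic parameter.

## 2. The dual complex and its models

Theorem A is local, and real systems can be complexified. So let $X$ be a ball in $\mathbb R^n$, and let $u$ take values in $\mathbb C^q$.

Let $V_k$ be the space of rows of $q$ polynomials of degree $\le k$ in $z=(z_1,\dots,z_n)$, with the monomials as an orthonormal basis. A section $A=\sum A_\alpha(x)z^\alpha$ of $V_k$ represents the operator $\sum A_\alpha\partial^\alpha$, so $J_k=V_k^*$.

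Let $I_k(x)\subset V_k$ be spanned by the rows of the operators $\partial^\beta\circ P$, $|\beta|\le k-m$, at $x$. Then $I_k=0$ for $k<m$, and $I_k$ is the annihilator of $R_k$ for $k\ge m$. So $I_k$ is a vector bundle, of rank $\ell_k$ say. Composition with $\partial_i$ acts on sections as $z_i+\partial_{x_i}$. Hence
$$I_k\subset I_{k+1},\qquad (z_i+\partial_{x_i})\,C^\infty(I_k)\subset C^\infty(I_{k+1}).\tag{2}$$

For $0\le j\le n$ put
$$E_j=\Lambda^j\mathbb C^n\otimes V_{d-j},\qquad K_j=\Lambda^j\mathbb C^n\otimes I_{d-j}.$$
Put also $E_{-1}=K_{-1}=\mathbb C^q$ and $E_j=K_j=0$ for $j>n$. Let $\iota_i$ denote contraction, and define $b:C^\infty(E_j)\to C^\infty(E_{j-1})$ by
$$b=\sum_i\iota_i(z_i+\partial_{x_i})\quad(j\ge1),\qquad bA=\sum_\alpha(-\partial)^\alpha A_\alpha\quad(j=0).$$
Then $b^2=0$, and $b$ preserves sections of $K_\bullet$. The transpose of $b$ is $-D$ for $j\ge1$, and is $u\mapsto j_du$ for $j=0$.

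Define $\delta:E_j\to E_{j-1}$ as $\sum\iota_iz_i$ for $j\ge1$, and as evaluation at $z=0$ for $j=0$. Put $A^\flat=\exp(-\partial_x\cdot\partial_z)A$, which is a finite sum. Then
$$(bA)^\flat=\delta A^\flat.\tag{3}$$

For $\zeta\in\mathbb C^n$ and $s>0$, put $(g_{\zeta,s}A)(z)=A(\zeta+sz)$. We have
$$\partial_{\zeta_i}g_{\zeta,s}=s^{-1}\partial_{z_i}\circ g_{\zeta,s},\qquad \partial_sg_{\zeta,s}=s^{-1}(z\cdot\partial_z)\circ g_{\zeta,s}.\tag{4}$$

A *model* is a sequence $I=(I_k)_{k\ge0}$ of fixed subspaces $I_k\subset V_k$ with
$$\dim I_k=\ell_k,\qquad I_k+\sum_i z_iI_k\subset I_{k+1}.$$
The set $Q$ of models is closed in a product of Grassmannians, so it is compact. It is invariant under all $g_{\zeta,s}$. A model defines spaces $K_j$ as above, and a differential $b_\zeta=g_{\zeta,1}^{-1}\,\delta\, g_{\zeta,1}$ on them. Explicitly, $b_\zeta=\sum\iota_i(z_i-\zeta_i)$ for $j\ge1$, and $b_\zeta$ is evaluation at $z=\zeta$ for $j=0$.

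**Lemma 1.** *For all sufficiently large $d$, the following hold.*

(a) *For every $I\in Q$, the complex of free $\mathbb C[\zeta]$-modules*
$$0\to K_n[\zeta]\to\dots\to K_0[\zeta]\to K_{-1}[\zeta]$$
*with differential $b_\zeta$ is exact.*

(b) *There is $d'\ge d$ such that every finite sequence $(I_k)_{k\le d'}$ satisfying the conditions defining $Q$ agrees, in degrees $\le d$, with an element of $Q$.*

*Proof.* (a) Homogenizing with a variable $z_0$ turns $I$ into a graded submodule $\tilde I\subset\mathbb C[z_0,z]^q$ with Hilbert function $(\ell_k)$.

Only finitely many monomial submodules have this Hilbert function (cf. [M]). Indeed, an infinite sequence of distinct ones would have a subsequence that stabilizes in each degree. Its limit is finitely generated, so it is contained in all late terms, and hence equal to them.

Graded Betti numbers do not decrease on passing to an initial submodule. Therefore $\operatorname{Tor}_*(\tilde I,\mathbb C)$ vanishes in all degrees above some $d_0$ independent of $I$. Since $z_0$ is injective on $\tilde I$, this Tor is the Koszul homology of $z_1,\dots,z_n$ on $\bigoplus I_k/I_{k-1}$.

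Let $K^{(d)}$ be our complex without its last term. The quotient $K^{(d+1)}/K^{(d)}$ is the degree $d+1$ part of that Koszul complex, tensored with $\mathbb C[\zeta]$. So for $d\ge d_0$ the inclusion of $K^{(d)}$ in the union of all the $K^{(k)}$ is a quasi-isomorphism. The union is the Koszul complex of $z-\zeta$ on $I_\infty[\zeta]$, where $I_\infty=\bigcup I_k$. The substitution $\zeta\mapsto\zeta+z$ shows that it resolves $I_\infty$. Finally, evaluation at $z=\zeta$ embeds $I_\infty$ in $\mathbb C[\zeta]^q$.

(b) The admissible sequences $(I_k)_{k\le d'}$ form a projective variety $Q_{d'}$. The images of the $Q_{d'}$ in $Q_d$ are Zariski closed and decrease with $d'$, so they stabilize. By compactness, a point in all the images lifts to $Q$. ∎

Fix $d\ge m+n$ large enough for Lemma 1, (S1) and (S3), and fix $d'$ as in (b).

## 3. An estimate on a dense open set

Let $\Pi_k(x;\zeta,s)$ be the orthogonal projection of $V_k$ onto $g_{\zeta,s}I_k(x)$. The next lemma is the only place where points of $X$ are discarded. Its proof is modelled on the genericity of Verdier's condition (w) [V].

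**Lemma 2.** *Given $k$ and $M'$, there is a dense open subset of $X$ such that, for $x$ in any compact subset of it,*
$$|\partial_x^\alpha\Pi_k(x;\zeta,s)|\le C(1+|\zeta|/s)^{|\alpha|}\qquad(|\alpha|\le M',\ \zeta\in\mathbb C^n,\ s>0).\tag{5}$$

*Proof.* Write $g=g_{\zeta,s}$ and $\rho=1+|\zeta|/s$, and let $g$ act on $W=\Lambda^{\ell_k}V_k$. We claim that $W$ has a finite partition into semialgebraic real-analytic submanifolds $Y$ on which
$$|gv|\le C(c)\,\rho\,|v|\,|gc|\qquad(c\in Y,\ v\in T_cY,\ \text{all }\zeta,s),\tag{6}$$
with $C(c)$ locally bounded on $Y$.

Take $\{0\}$ as one piece. For a semialgebraic analytic submanifold $Y\subset W\setminus0$ of positive dimension, let $C(c)\in[0,\infty]$ be the best constant in (6). This is a semialgebraic function.

Suppose $C(c)=\infty$ on an open subset of $Y$. By semialgebraic choice there are semialgebraic functions $\zeta(c,t)$ and $s(c,t)$, for $0<t<1$, such that
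$$\max_{v\in T_cY,\ |v|=1}|gv|\ge t^{-1}\rho\,|gc|.$$
We use Puiseux's theorem with parameters [Pa]. After shrinking the open set, and for small $t$, a real semialgebraic function $f(c,t)$ is either zero or of the form $t^af_1(c,t^{1/p})$. Here $f_1$ is analytic and nonvanishing up to $t=0$. In both cases $|\partial_vf|\le C|f|$ for unit vectors $v$, uniformly as $t\to0$.

Apply this to $s$ and to the real coordinates of $\zeta$ and of $gc$. By (4),
$$|gv|\le|\partial_v(gc)|+|(\partial_vg)c|\le C|gc|+Cs^{-1}\bigl(|\partial_v\zeta|+|\partial_vs|\bigr)|gc|\le C'\rho\,|gc|.$$
This is a contradiction for small $t$. Hence $C(c)$ is finite and continuous outside a closed semialgebraic subset of $Y$ of smaller dimension. Stratifying that subset and repeating proves the claim.

Now let $\omega:X\to W$ be smooth. The finitely many locally closed sets $\omega^{-1}(Y)$ cover $X$, so their interiors have dense union. On these interiors $\partial_i\omega$ is tangent to $Y$, and (6) gives $|g\,\partial_i\omega|\le C\rho|g\omega|$ locally uniformly.

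Take for $\omega$ the exterior product of a frame of $I_k$, and apply this result to $\omega$ and to its derivatives of order $<M'$. On a dense open set we get
$$|g\,\partial^\alpha\omega|\le C\rho^{|\alpha|}|g\omega|\qquad(|\alpha|\le M').$$
Finally, $\Pi_k=\Psi(g\omega)$ for a fixed smooth function $\Psi$ on $W\setminus0$ that is homogeneous of degree zero. The chain rule gives (5). ∎

## 4. A Liouville theorem for the models

In this section $I\in Q$ is a model, and we write $b$ for $b_\zeta$. For $\kappa>0$, let $\mathcal F_j$ be the space of entire maps $A:\mathbb C^n\to K_j$ with
$$\|A\|^2=\int_{\mathbb C^n}|g_{\zeta,1}A(\zeta)|^2e^{-|\zeta|^2/2\kappa}<\infty.\tag{7}$$
The operator $b:\mathcal F_j\to\mathcal F_{j-1}$ is bounded, since it is conjugate to $\delta$.

**Lemma 3.** *For $j\ge0$, every $A\in\mathcal F_j$ can be written as $A=bG+A'$, with $\|G\|\le C\|A\|$ and $\|A'\|\le C\|bA\|$.*

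*Proof.* We follow the scheme of cohomology with bounds [H, §7.6]. Compactness of $Q$ removes the usual polynomial loss.

Let $\mathcal B_j$ be the image sheaf of $b:\mathcal O(K_{j+1})\to\mathcal O(K_j)$. By Lemma 1 and the flatness of $\mathcal O$ over $\mathbb C[\zeta]$, we have $\mathcal B_j=\ker b$ for $j\ge0$. Norms over subsets of $\mathbb C^n$ are defined as in (7).

*Step 1. For each $\rho$ there are $\rho'$ and $C$ such that, for all $a\in\mathbb C^n$, each section $A$ of $\mathcal B_j$ on $B(a,\rho')$ equals $bG$ on $B(a,\rho)$, with $\|G\|_{B(a,\rho)}\le C\|A\|_{B(a,\rho')}$.*

The substitution
$$A(\zeta)\mapsto e^{-\bar a\cdot\zeta/2\kappa-|a|^2/4\kappa}\,g_{a,1}A(a+\zeta)$$
preserves norms, moves $a$ to $0$, and replaces $I$ by $g_{a,1}I$. The substitution $A(\zeta)\mapsto t^{\max(j,0)}g_{0,t}A(t\zeta)$ rescales the radii and replaces $I$ by $g_{0,t}I$. Both intertwine the differentials. So it suffices to treat $a=0$, $\rho'=1$ and some $\rho>0$, uniformly in $I\in Q$. By compactness, it suffices to do this near a given $I$.

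We use Douady's theorem on privileged neighbourhoods [Do, §7]. It says that a finite free resolution of a coherent sheaf near $0$ remains exact, with complemented kernels and images, on the Banach spaces $C(\Delta)\cap\mathcal O(\operatorname{int}\Delta)$. This holds for suitable arbitrarily small compact polycylinder neighbourhoods $\Delta$ of $0$.

Choose such a $\Delta\subset B(0,1)$. On these Banach spaces there are bounded operators $h$ with $bh+hb=1$ in degrees $\ge0$.

For a nearby model, identify its spaces with the $K_j$ by orthogonal projection. Its differential $b'$ is close to $b$ in operator norm. So $T=b'h+hb'$ has a uniformly bounded inverse in degrees $\ge0$, and it commutes with $b'$.

By Cartan's Theorem B, a section $A$ of the image sheaf on $B(0,1)$ equals $b'G_0$ for some holomorphic $G_0$. Then $G_0=b'T^{-1}hG_0+T^{-1}hA$. So $A=b'(T^{-1}hA)$ on $\Delta$, with a uniform bound.

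*Step 2.* For $\rho\ge2n$, let $\mathcal U_\rho$ be the cover of $\mathbb C^n$ by the balls of radius $\rho$ centred on $\mathbb Z^{2n}$. Give Čech cochains the $\ell^2$ sum of the norms (7). *For $p\ge1$, each holomorphic $K_j$-valued $p$-cocycle $c$ of finite norm is the coboundary of a holomorphic cochain of norm at most $C\|c\|$.*

Replacing $g_{\zeta,1}$ by $g_{\zeta,L}$ in (7) gives an equivalent metric. By (4), the holomorphic subbundle $\zeta\mapsto g_{\zeta,L}K_j$ of the flat bundle $E_j$ has second fundamental form $O(1/L)$. Its curvature is therefore $O(L^{-2})$. For large $L$, the Gaussian factor makes the metric uniformly Nakano positive.

The Hörmander–Nakano theorem [De, VIII.6.1] then solves $\bar\partial$ in positive degrees, with a uniform $L^2$ bound, on every convex open set. In the Čech–Dolbeault double complex of $L^2$ forms, the other direction is exact with bounds by a periodic partition of unity. The usual diagram chase proves the assertion.

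*Step 3. Let $j\ge-1$, $p\ge0$ and $\rho\ge 2n$. There is $\rho'$ such that each $\mathcal B_j$-valued $p$-cocycle $c$ on $\mathcal U_{\rho'}$ restricts on $\mathcal U_\rho$ to $bc'$, where $c'$ is a cocycle and $\|c'\|\le C\|c\|$.*

Use descending induction on $j$, starting from $\mathcal B_n=0$. By Step 1, after shrinking the radii, $c=be$ for a cochain $e$. Its Čech coboundary $\check\delta e$ is a cocycle with values in $\ker b=\mathcal B_{j+1}$. By induction, after shrinking again, $\check\delta e=be'$ for a cocycle $e'$. By Step 2, $e'=\check\delta e''$. Take $c'=e-be''$. Each of these choices is bounded.

The case $p=0$ says that a global section of $\mathcal B_j$ of finite norm has a preimage under $b$ with controlled norm. Apply this to $bA$ to obtain $A'$, and then to $A-A'$ to obtain $G$. ∎

For $\kappa\ge0$, define operators on $E_j$-valued tempered distributions in $y\in\mathbb R^n$ by
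$$Z_i=-\partial_{y_i}+\kappa y_i,\qquad U_\kappa=\exp(Z\cdot\partial_z).$$
Both $U_\kappa$ and $U_\kappa^{-1}$ are polynomials of degree $\le d$ in the commuting operators $Z_i$.

**Proposition 4.** *Assume that $\kappa>0$, or that $\kappa=0$ and $V_0\subset I_d$. Let $j\ge0$, and let $F\in U_\kappa\mathcal S'(\mathbb R^n;K_j)$ satisfy*
$$\delta F=0,\qquad\langle F,\delta U_\kappa\psi\rangle=0\quad\text{for all }\psi\in\mathcal S(\mathbb R^n;K_{j+1}).$$
*Then $F=0$.*

*Proof.* Write $U=U_\kappa$.

Suppose first that $\kappa=0$. Since $V_0\subset I_d$, the last map in Lemma 1(a) is onto. The complex therefore splits, and it is exact at every value of $\zeta$. So the bundles $L_j(\eta)=g_{-i\eta,1}K_j$ form an exact complex under $\delta$. The Fourier transform $\hat F$ is a distribution section of the bundle $\ker\delta|_{L_j}=\delta L_{j+1}$. It is orthogonal to all test sections of that bundle, so it vanishes.

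Now let $\kappa>0$. The Bargmann transform identifies $L^2$ with the Fock space of weight $e^{-|\zeta|^2/2\kappa}$, and $Z_i$ with multiplication by $\zeta_i$. It thus identifies $\mathcal F_j$ with $\{A\in\mathcal S'(K_j):UA\in L^2\}$, normed by $\|UA\|_{L^2}$, and it identifies $b$ with $U^{-1}\delta U$. In the rest of this proof, norms are $L^2$ norms.

Let $\mathcal N$ be the number operator, so that $\mathcal NZ_i=Z_i(\mathcal N+1)$. For $0<t\le1$ put $\Theta=\theta(\mathcal N)$, where $\theta(k)=(1+tk)^{-p}$. Fix $p$ so large that $\Theta F\in L^2$ and that the orthogonality hypothesis extends by continuity to all $\psi\in\Theta\mathcal F_{j+1}$.

With $(\nabla\theta)(k)=\theta(k)-\theta(k+1)$, we have
$$\Theta':=U\Theta U^{-1}=\sum_{|\alpha|\le d}\frac1{\alpha!}\,Z^\alpha(\nabla^{|\alpha|}\theta)(\mathcal N)\,\partial_z^\alpha.$$
The operator $Z^\alpha$ has norm $O((1+k)^{|\alpha|/2})$ on the $k$-th eigenspace of $\mathcal N$. Also
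$$|\nabla^l\theta(k)|\le C\Bigl(\frac t{1+tk}\Bigr)^l\theta(k),\qquad\frac{t\sqrt{1+k}}{1+tk}\le\sqrt t,\qquad\theta(k)\le C\theta(k+d).$$
Hence $\Theta'-\Theta=T_1\Theta=\Theta T_2$, where $T_1$ and $T_2$ have norm $O(\sqrt t)$ on $L^2$.

Put $a=\|\Theta F\|$. Then $\Theta'F=U\Theta U^{-1}F$ lies in $U\mathcal F_j$, and it differs from $\Theta F$ by $O(\sqrt t\,a)$. Since $\delta\Theta F=0$, Lemma 3 gives $G\in\mathcal F_{j+1}$ with
$$\|UG\|\le Ca,\qquad\|\Theta F-\delta UG\|\le C\sqrt t\,a.$$
Moreover,
$$\langle\Theta F,\delta UG\rangle=\langle F,\delta U\Theta G\rangle-\langle\Theta F,\delta T_2UG\rangle=O(\sqrt t\,a^2).$$
Thus $a^2\le C\sqrt t\,a^2$. For small $t$ this gives $\Theta F=0$, so $F=0$. ∎

## 5. The main estimate

### 5.1. Wave packets

For $\lambda\ge1$ put $s_\lambda(\xi)=(\lambda^2+|\xi|^2)^{1/4}$, and let $S_\lambda$ be the corresponding Fourier multiplier. Let $\mathsf w$ act as $|\alpha|+j$ on the $z^\alpha$-component of $E_j$ for $j\ge0$, and as $0$ on $E_{-1}$. Then $0\le\mathsf w\le d$, and $\mathsf w$ commutes with $\delta$.

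For $\nu=(x_0,\xi_0)\in\mathbb R^{2n}$, write $s=s_\lambda(\xi_0)$. For $E_j$-valued $F$, define
$$F^\nu(y)=s^{\mathsf w-n/2}e^{-i\xi_0\cdot y/s}F(x_0+y/s),\qquad\sigma(\eta)=\sigma_{\xi_0}(\eta)=s_\lambda(\xi_0+s\eta)/s.$$
Then
$$\langle S_\lambda^{\mathsf w}F,S_\lambda^{\mathsf w}F_1\rangle=\langle F^\nu,\sigma(-i\partial_y)^{2\mathsf w}F_1^\nu\rangle.\tag{8}$$

The function $\sigma^2$ is the length of the vector $s^{-2}(\lambda,\xi_0+s\eta)$, which is a unit vector at $\eta=0$. So $|\sigma^2-1|\le|\eta|/s$ and $\sigma^2\ge s^{-2}$. Treating $|\eta|\le s/2$ and $|\eta|>s/2$ separately, and then differentiating, we obtain for integers $0\le k\le d$
$$\tfrac14\langle\eta\rangle^{-2}\le\sigma^2\le2\langle\eta\rangle,\qquad|\partial^\beta(\sigma^{2k}-1)|\le C_\beta s^{-1}\langle\eta\rangle^{d+2|\beta|}.\tag{9}$$

Let $h_\gamma$ be the Hermite functions, and put
$$\|f\|_{(M)}^2=\sum_\gamma(1+|\gamma|)^M|\langle f,h_\gamma\rangle|^2.$$
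For integers $M\ge0$ this norm is equivalent to $\sum_{|\alpha|+|\beta|\le M}\|y^\alpha\partial^\beta f\|_{L^2}$, and $\|\cdot\|_{(-M)}$ is its dual.

**Lemma 5.** *There are an integer $M\ge0$ and a constant $C_0$, depending only on $n$ and $d$, such that*
$$\|S_\lambda^{\mathsf w}F\|_{L^2}^2\le C_0^2\int|\langle F^\nu,h_0\rangle|^2d\nu,\qquad\int\|F^\nu\|^2_{(-M)}d\nu\le C_0^2\|S_\lambda^{\mathsf w}F\|_{L^2}^2.$$

*Proof.* Work in a component on which $\mathsf w=k$. Plancherel's theorem in $x_0$ and the substitution $\xi_0=\xi+s_\lambda(\xi)\eta$ give
$$\int|\langle F^\nu,\psi\rangle|^2d\nu=c_n\int s_\lambda(\xi)^{2k}|\hat F(\xi)|^2\Bigl[\int\sigma_\xi(\eta)^{2k-n}\bigl|\hat\psi\bigl(-\eta/\sigma_\xi(\eta)\bigr)\bigr|^2d\eta\Bigr]d\xi.$$
For $\psi=h_0$, the region $|\eta|\le1/2$ bounds the bracket from below. By (9), the bracket is at most $C\sup\langle\eta\rangle^{N}|\hat\psi(\eta)|^2$ for some $N=N(n,d)$. For $\psi=h_\gamma$ this bound grows polynomially in $\gamma$. Sum over $\gamma$ with $M$ large. ∎

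### 5.2. Blowing up

Put $M'=2M+2d$. **Define $X_0$** to be the intersection of the dense open sets given by Lemma 2 for this $M'$ and all $k\le d'$.

Fix a point of $X_0$ and take it as the origin. Write $B_\rho$ for the ball of radius $\rho$ about it. For small $r>0$, replace $P$ by
$$P^r=r^mP(rx,r^{-1}\partial)\quad\text{on }B_3.$$
From now on $I_k$, $K_j$ and $\Pi_k$ refer to $P^r$. The new projection at $(x;\zeta,s)$ is the old one at $(rx;\zeta/r,s/r)$. So (5) becomes
$$|\partial_x^\alpha\Pi_k(x;\zeta,s)|\le Cr^{|\alpha|}(1+|\zeta|/s)^{|\alpha|}\qquad(x\in B_3,\ k\le d',\ |\alpha|\le M').\tag{10}$$
The coefficients of $P^r$ converge in $C^\infty$ to those of $p(0,\partial)$ as $r\to0$. All constants below are independent of small $r$.

Let $\phi=|x|^2/2$, and put
$$\|A\|_\lambda=\|S_\lambda^{\mathsf w}(e^{\lambda\phi}A^\flat)\|_{L^2}.$$
Let $H_j$ be the completion of $C_c^\infty(B_2;K_j)$ in this norm. It is a space of $K_j$-valued distributions supported in $\bar B_2$, and different values of $\lambda$ give equivalent norms on it. By (3), $b:H_j\to H_{j-1}$ is bounded. Call $A\in H_j$ *$\lambda$-minimal* if it is orthogonal to $bH_{j+1}$ for the norm $\|\cdot\|_\lambda$.

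**Lemma 6.** *For each $\varepsilon>0$ there is $C$ with the following property. Let $r\le1/C$, $\lambda\ge C$ and $0\le j\le n$. Let $A\in H_j$ be $\lambda$-minimal, and put $F=e^{\lambda\phi}A^\flat$. Then for all $\nu=(x_0,\xi_0)$ with $|x_0|\le1$,*
$$|\langle F^\nu,h_0\rangle|\le\varepsilon\|F^\nu\|_{(-M)}+C\|\delta F^\nu\|_{(-M)}.$$

*Proof.* Otherwise there is a sequence of data, with $j$ fixed, $r\to0$ and $\lambda\to\infty$, for which
$$\|F^\nu\|_{(-M)}=1,\qquad|\langle F^\nu,h_0\rangle|\ge\varepsilon,\qquad\|\delta F^\nu\|_{(-M)}\to0.$$
Put $\zeta=\lambda x_0-i\xi_0$, $\kappa=\lambda/s^2$ and $g=g_{\zeta,s}$. Then $s\to\infty$, $0<\kappa\le1$ and $|\zeta|\le s^2$.

Pass to a subsequence along which $\kappa\to\kappa_\infty$, $F^\nu\to F_\infty$ weakly for $\|\cdot\|_{(-M)}$, and $gI_k(x_0)\to I_k^\infty$ for $k\le d'$. Then $F_\infty\ne0$ and $\delta F_\infty=0$. We verify the remaining hypotheses of Proposition 4, which will give a contradiction.

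*The limit is a model.* Put $\Pi_k^\nu(y)=\Pi_k(x_0+y/s;\zeta,s)$ for $|y|<2s$. By (10) and $|\zeta|\le s^2$,
$$|\partial_y^\alpha\Pi_k^\nu|\le C(2r)^{|\alpha|}\qquad(|\alpha|\le M').\tag{11}$$
For $v\in V_k$, apply (2) to the section $g^{-1}\Pi_kv$ of $I_k$. This shows that $(z_i+\partial_{y_i})\Pi_k^\nu v$ takes values in $gI_{k+1}$. Setting $y=0$ and using (11), we get $z_iI_k^\infty\subset I_{k+1}^\infty$. Clearly $I_k^\infty\subset I_{k+1}^\infty$. By Lemma 1(b), the sequence $(I_k^\infty)_{k\le d}$ comes from a model. Denote the spaces of that model by $K_j^\infty$.

*The case $\kappa_\infty=0$.* Along a further subsequence, $\zeta/s^2\to-i\theta$ for a real unit vector $\theta$. Hence
$$s^{-2m}P^r(x_0,\zeta+sz)\to p(0,-i\theta).$$
By ellipticity, the rows of this constant matrix span $V_0$. So $V_0\subset I_m^\infty\subset I_d^\infty$.

*The limit takes values in the model.* Define
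$$(TA)(y)=s^{-n/2}e^{-i\xi_0\cdot y/s}(e^{\lambda\phi}A)(x_0+y/s).$$
Then $T\partial_{x_i}=-(\zeta_i+sZ_i)T$, where $Z_i=-\partial_{y_i}+\kappa y_i$. Since $s^{\mathsf w}=s^jg_{0,s}$ on $E_j$, it follows that
$$F^\nu=s^jg_{0,s}\,e^{(\zeta+sZ)\cdot\partial_z}TA=U_\kappa\tilde A,\qquad\text{where }\tilde A=s^jg\,TA.\tag{12}$$
The distribution $\tilde A$ takes values in $gK_j(x_0+y/s)$.

Choose a real $\chi\in C_c^\infty(B_1)$ equal to $1$ near $0$, and put $\chi_s(y)=\chi(y/s)$. Let $\Pi^\nu$ and $\Pi^\infty$ be the orthogonal projections of $E_\bullet$ onto $gK_\bullet(x_0+y/s)$ and $K_\bullet^\infty$. For $\psi\in\mathcal S$, (11) gives
$$\chi_s\psi\to\psi\quad\text{and}\quad\chi_s\Pi^\nu\psi\to\Pi^\infty\psi\qquad\text{in }\|\cdot\|_{(M')}.\tag{13}$$
So we can pass to the limit in $\langle U_\kappa^{-1}F^\nu,\chi_s(1-\Pi^\nu)\psi\rangle=0$. This shows that $U_{\kappa_\infty}^{-1}F_\infty$ takes values in $K_j^\infty$.

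*Orthogonality.* Let $\psi\in\mathcal S(\mathbb R^n;K_{j+1}^\infty)$. In the notation of (12), $\chi_s\Pi^\nu\psi=\tilde G$ for some $G\in C_c^\infty(B_2;K_{j+1})$. Minimality of $A$, together with (3), (8) and (12), gives
$$\bigl\langle F^\nu,\ \sigma(-i\partial_y)^{2\mathsf w}\,\delta U_\kappa(\chi_s\Pi^\nu\psi)\bigr\rangle=0.$$
By (9), the operator $\sigma(-i\partial_y)^{2\mathsf w}-1$ has norm $O(1/s)$ from $\|\cdot\|_{(2M+d)}$ to $\|\cdot\|_{(M)}$. By (13), the second entry of the pairing therefore converges to $\delta U_{\kappa_\infty}\psi$ in $\|\cdot\|_{(M)}$. Hence $\langle F_\infty,\delta U_{\kappa_\infty}\psi\rangle=0$.

Proposition 4 now gives $F_\infty=0$, a contradiction. ∎

### 5.3. Removing the weight

Write $(f,A)$ for the integrated bilinear pairing of $E_j^*$-valued and $E_j$-valued functions.

**Proposition 7.** *There are $c\in(0,1)$ and $C$ such that the following holds for all small $r$ and $0\le j\le n$. Let $f\in C^\infty(B_3;E_j^*)$ satisfy $(f,bG)=0$ for all $G\in C_c^\infty(B_2;K_{j+1})$. Then there is $u\in H^{-2d}(\mathbb R^n;E_{j-1}^*)$ with*
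$$(u,bA)=(f,A)\quad\text{for all }A\in C_c^\infty(B_c;K_j),\qquad\|u\|_{H^{-2d}}\le C\|f\|_{C^d(\bar B_2)}.$$

*Proof.* First let $A$ be $\lambda$-minimal, let $F=e^{\lambda\phi}A^\flat$, and let $\tau>0$. Uniformly in $x_0$,
$$\bigl\|\bigl(e^{-\tau\phi(x_0+\cdot/s)}-e^{-\tau\phi(x_0)}\bigr)h_0\bigr\|_{(M)}\le C_\tau\lambda^{-1/2}.$$
Use Lemma 6 when $|x_0|\le1$, and the bound $e^{-\tau\phi(x_0)}\le e^{-\tau/2}$ otherwise. For all $\nu$ we get
$$|\langle(e^{-\tau\phi}F)^\nu,h_0\rangle|\le\bigl(\varepsilon+e^{-\tau/2}+C_\tau\lambda^{-1/2}\bigr)\|F^\nu\|_{(-M)}+C_\varepsilon\|\delta F^\nu\|_{(-M)}.$$

Take $L^2$ norms in $\nu$, and apply Lemma 5 and the inequality $s_{\lambda-\tau}\le s_\lambda$. Fix $\varepsilon$ small, then $\tau$ large, then $\lambda_0$ large. For all small $r$, all $\lambda\ge\lambda_0$ and all $\lambda$-minimal $A$, this gives
$$\|A\|_{\lambda-\tau}\le\tfrac14\|A\|_\lambda+C\|bA\|_\lambda.\tag{14}$$

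Choose $c\in(0,1)$ with $e^{\tau c^2/2}\le2$, and let $A\in C_c^\infty(B_c;K_j)$ be arbitrary. Put
$$\lambda_k=\lambda_0+k\tau,\qquad\mu_k=\inf\{\|A-bG\|_{\lambda_k}:G\in C_c^\infty(B_2;K_{j+1})\}.$$
The element of least $\lambda_{k+1}$-norm in $A+\overline{bH_{j+1}}$ is $\lambda_{k+1}$-minimal, and its image under $b$ is $bA$. So (14) gives
$$\mu_k\le\tfrac14\mu_{k+1}+C\|bA\|_{\lambda_{k+1}}.$$

Any smooth $A_1$ supported in $B_c$, of any degree, satisfies
$$\|A_1\|_{\lambda_k}\le C(1+k)^d\,2^k\|A_1\|_{H^{2d}}.$$
Applied to $A$, this shows that $4^{-k}\mu_k\to0$. Applied to $bA$, it lets us sum the recursion, and we obtain $\mu_0\le C\|bA\|_{H^{2d}}$.

Now $(f,A)=(f,A-bG)$ for every $G$. Since $\flat$ has an inverse that is a differential operator of order $\le d$,
$$|(f,A)|\le C\|f\|_{C^d(\bar B_2)}\,\mu_0\le C\|f\|_{C^d(\bar B_2)}\|bA\|_{H^{2d}}.$$
The Hahn–Banach theorem gives $u$. ∎

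## 6. Proof of Theorem A

Work at a point of $X_0$, taken as the origin.

**Parts 1 and 2.** Let $\omega$ be a smooth cocycle of (1) of degree $j+1\ge1$ near $0$. By (S2), $\omega=Df$ for a smooth $f$ with values in $\Lambda^jT^*\otimes J_{d-j}=E_j^*$. After a dilation with small $r$, these objects are defined on $B_3$. Since $Df$ annihilates $K_{j+1}$, Proposition 7 applies and gives $u$.

The distribution $v=f-b^tu$ on $B_c$ annihilates $K_j$. So it is a section of $\Lambda^jT^*\otimes R_{d-j}$, and it satisfies $Dv=\omega$.

It remains to replace $v$ by a smooth primitive. Map $\omega$ and $v$ to the elliptic complex $C^\bullet$ of (S3), keeping the same notation. An elliptic complex has a properly supported pseudodifferential parametrix $H$ with $1=DH+HD+N$, where $N$ is smoothing and commutes with $D$. Thus
$$\omega=D(H\omega+Nv),$$
and $H\omega+Nv$ is smooth. By (S3), the class of $\omega$ in $\mathcal H^{j+1}_0$ vanishes. This proves part 1, and part 2 follows from (S1).

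**Part 3.** Lift the given element of $R_k(0)$ to a formal solution. By Borel's lemma, this is the Taylor series of a smooth function $v$, and $Pv$ is flat at $0$.

For the undilated operator, put $f(x)=j_dv(x)\circ\Pi_d(x;0,1)\in V_d^*$. Every smooth section of $I_d$ is an operator of the form $A'\circ P$. So $f$ is flat at $0$.

Now dilate, and put $v_r(x)=v(rx)$ and $f_r(x)=f(rx)\circ g_{0,r}$. Then $f_r$ agrees with $j_dv_r$ on $K_0$, and $f_r=O(r^\infty)$ in $C^d(\bar B_2)$. Proposition 7 with $j=0$ gives $u_r$ such that
$$P^ru_r=P^rv_r\ \text{ on }B_c,\qquad\|u_r\|_{H^{-2d}}=O(r^\infty).$$
Also $P^rv_r=O(r^\infty)$ in $C^\infty$. The interior elliptic estimates for $P^r$ are uniform in $r$. They show that $u_r$ is smooth, and that each of its derivatives at $0$ is $O(r^\infty)$.

Hence $v(x)-u_r(x/r)$ solves $Pu=0$ near $0$, and its $k$-jet tends to the given one as $r\to0$. The $k$-jets of solution germs form a linear subspace of the finite-dimensional space $R_k(0)$. We have shown that this subspace is dense, so it is all of $R_k(0)$. ∎

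## 7. Proof of Theorem B

In this section $z$ and $w$ are complex coordinates on $\mathbb R^4=\mathbb C^2$.

Pliś [Pl] constructed elliptic operators with compactly supported null solutions. We need one whose principal part has constant coefficients and whose other terms are at least two orders lower. We construct it by the gluing method of Pliś and Cohen [C].

**Lemma 8.** *For some $q$ there are a nonzero $v\in C^\infty(\mathbb C;\mathbb C^q)$ supported in $|z|\le1$, and a $q\times q$ differential operator $B$ of order $\le11$ with coefficients in $C_c^\infty(\{|z|<2\})$, such that $\bar\partial^{13}v=Bv$.*

*Proof.* **Exact solutions.** Let
$$y(\tau)=c\int_{\mathbb R} e^{i\tau\sigma-\sigma^{14}/14}\,d\sigma,\qquad y(0)=1.$$
This is a Schwartz function, and $y^{(13)}=-\tau y$. Put
$$t=1-|z|^2,\qquad\Omega=\bar z\bar\partial-z\partial,\qquad J=\begin{pmatrix}0&1\\\Omega&0\end{pmatrix},\qquad B_0=z^{13}(t\,\Omega^{11}-\Omega^{10}J).$$
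The operator $B_0$ has order $11$. For a positive integer $N$ and $z\ne0$, let
$$u_N=z^{-N}\,y\bigl(N^{11/14}(t-N^{-1/2})\bigr)\begin{pmatrix}1\\N^{1/2}\end{pmatrix}.$$
Then $\Omega u_N=Nu_N$ and $Ju_N=N^{1/2}u_N$. Since $\bar\partial t=-z$,
$$\bar\partial^{13}u_N=z^{13}N^{11}(t-N^{-1/2})u_N=B_0u_N.$$

**Cutting off.** Choose $a>0$ with $|y|\ge\frac12$ on $[-a,a]$. Starting from a large $N_1$, put
$$N_{j+1}=N_j+\lfloor2aN_j^{5/7}\rfloor,\qquad t_j=N_j^{-1/2}.$$
Then $t_j-t_{j+1}\sim aN_j^{-11/14}$.

Let $\Phi$ satisfy $\Phi'(t)=1/(2t^2(1-t))$ on $(0,1)$. Then $e^{\Phi}=O(t^\infty)$ as $t\to0$. Choose $c_j>0$ so that $c_j|z|^{-N_j}=e^{\Phi(t)}$ at $t=t_j$. On the interval $|t-t_j|\le N_j^{-10/13}$,
$$\frac d{dt}\Bigl(\log\bigl(c_j|z|^{-N_j}\bigr)-\Phi\Bigr)=\frac{N_j-t^{-2}}{2(1-t)}=O\bigl(N_j^{3/2}|t-t_j|\bigr).$$
Since $\frac32<\frac{20}{13}$, we have $c_j|z|^{-N_j}=(1+o(1))e^\Phi$ on this interval.

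Take $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. Put
$$U_j=c_j\,\chi\bigl(N_j^{10/13}(t-t_j)\bigr)u_{N_j}.$$
On the support of $U_j$ we have $N_j\sim t^{-2}$. So at most $O(t^{-2})$ of the $U_j$ are nonzero at any point. Each derivative of $U_j$ is $O(t^{-C}e^\Phi)$, with $C$ depending on the derivative.

Where the cutoff is not locally constant, the argument of $y$ has modulus at least a constant times $N_j^{11/14-10/13}$. This exponent is positive. Hence $(\bar\partial^{13}-B_0)U_j$ and all its derivatives are $O(t^\infty)e^\Phi$, uniformly in $j$.

**A lower bound.** For small $t>0$, choose $j$ with $t_j$ nearest to $t$. The first component of $U_j$ has modulus at least $(\frac12-o(1))e^\Phi$.

If $i\ne j$ and $U_i\neq0$ at this point, then $N_i\sim N_j$ and $|t-t_i|\ge|t_i-t_j|/2$. So $N_i^{11/14}|t-t_i|\ge a|i-j|/3$. The first component of $U_i$ therefore has modulus at most $C|i-j|^{-2}e^\Phi$.

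Fix a large integer $p$, and put
$$v^{(l)}=\sum_{j\equiv l\bmod p}U_j\qquad(1\le l\le p).$$
The preceding bounds give $\max_l|v^{(l)}|\ge e^\Phi/4$ on some interval $0<t\le t_0$. Add a block $v^{(0)}\in C_c^\infty(\{|z|<1\};\mathbb C^2)$ that does not vanish where $t\ge t_0$. Then $v=(v^{(0)},\dots,v^{(p)})$ has no zero in the open unit disc, and it extends smoothly by zero.

**Absorbing the error.** Let $B_0$ act on each block, and put
$$W=\frac{\bigl((\bar\partial^{13}-B_0)v\bigr)\,v^*}{|v|^2}\qquad(|z|<1).$$
By the estimates above, every derivative of $W$ is $O(t^\infty)$. So $W$ extends smoothly by zero. Take $B=\chi_1B_0+W$, where $\chi_1\in C_c^\infty(\{|z|<2\})$ equals $1$ on the unit disc. ∎

### The system

First let $n=4$. Choose a sequence $(a_j,w_j)$ in $\Gamma\times\mathbb C$ whose every tail is dense in that set. Since $\Gamma$ is closed and nowhere dense, we can choose inductively pairwise disjoint closed discs
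$$\Delta_j\subset\{|z-a_j|<1/j\}\setminus\Gamma.$$
Every open set meeting $\Gamma\times\mathbb C$ then contains $\Delta_j\times\{w_j\}$ for some $j$.

Translating and rescaling Lemma 8 gives nonzero functions $v_j(z)$ and operators $B_j$ of order $\le11$. Both are supported in the interior of $\Delta_j$, and $\bar\partial_z^{13}v_j=B_jv_j$. Let $B_j^t$ be the formal transpose, and put
$$L=\bar\partial_z^{13}+\sum_j\frac1{k_j}\,B_j^t\,(w-w_j)\partial_w,\qquad f_0=\sum_j\epsilon_j\,\overline{v_j(z)}\,(w-w_j)^{k_j}.$$
Choose the positive integers $k_j$ so large that the coefficients of $L$ converge in $C^\infty(\mathbb C^2)$. Then choose $\epsilon_j>0$ so small that the series for $f_0$ also converges in $C^\infty(\mathbb C^2)$.

The sum in $L$ has order $\le12$, and
$$[L,\bar\partial_w]=0,\qquad\bar\partial_wf_0=0.$$
Our system is
$$Lu=f_0,\qquad\bar\partial_wu=0.\tag{15}$$
To write it with a single order, put
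$$Pu=\bigl(Lu,\ (\partial^\gamma\bar\partial_wu)_{|\gamma|\le12}\bigr),\qquad f=(f_0,0).$$

**Ellipticity.** The principal symbol of $P$ is constant. It is injective for real $\xi\neq0$, because the symbols of $\bar\partial_z$ and $\bar\partial_w$ have no common nonzero real zero.

**Formal integrability.** Consider the operators
$$\partial_z^{a}\,\partial_w^{b}\,\bar\partial_z^{c}\,L^{e}\,\bar\partial_w^{l}\qquad(a,b,e,l\ge0,\ \ 0\le c\le12).\tag{16}$$
Their principal symbols run once through all monomials, times the identity matrix. So the rows of those of order $\le k$ form a frame of $V_k$.

Since $L$ and $\bar\partial_w$ commute, composition on the right with them raises $e$ and $l$ respectively. Hence, for $k\ge13$, the space $I_k$ is spanned by the rows in this frame with $(e,l)\ne(0,0)$. So $I_k$ has constant rank and $I_{k+1}\cap V_k=I_k$. By duality, $P$ is formally integrable.

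**Formal solvability.** A formal power series $u$ at a point is specified by freely prescribing the values there of the operators (16) applied to $u$. Prescribe the value of $\partial_z^a\partial_w^b\bar\partial_z^cL^{e-1}f_0$ when $e\ge1$ and $l=0$, and prescribe zero otherwise. Then every operator (16) annihilates $Lu-f_0$ and $\bar\partial_wu$ at that point. So $u$ solves (15) formally.

**Non-solvability.** Suppose $u$ solves (15) on an open set meeting $\Gamma\times\mathbb C$. By ellipticity $u$ is smooth, and it is holomorphic in $w$. Choose $j$ such that the open set contains $\Delta_j\times\{w_j\}$.

Let $u_j(z)$ be the coefficient of $(w-w_j)^{k_j}$ in the Taylor series of $u$ at $w_j$. The operator $(w-w_j)\partial_w$ multiplies this coefficient by $k_j$. So on $\Delta_j$,
$$(\bar\partial_z^{13}+B_j^t)u_j=\epsilon_j\bar v_j.$$
Pairing with $v_j$ and integrating by parts gives
$$0<\epsilon_j\int|v_j|^2=\int(-\bar\partial_z^{13}v_j+B_jv_j)\cdot u_j=0,$$
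a contradiction. By (S1), $\mathcal H^1_x\ne0$ at every $x\in\Gamma\times\mathbb C$.

For $n>4$, add the equations $\partial_{x_i}u=0$ for $i>4$, and treat these derivatives exactly like $\bar\partial_w$.

**The homogeneous example.** Add a scalar unknown $u_0$, and consider
$$Pu-fu_0=0,\qquad\partial^\gamma u_0=0\quad(1\le|\gamma|\le13).$$
This system is elliptic and has constant principal symbol. At each point, fix a formal solution $\hat u$ of $Pu=f$. The $k$-jet solutions at that point are the pairs $(u,u_0)$ with $u_0$ constant and $u\in u_0\,j_k\hat u+R_k$. So the system is formally integrable, and it has formal solutions with $u_0=1$ at every point.

Every actual solution near a point of $\Gamma\times\mathbb R^{n-2}$ has $u_0=0$, since otherwise $u/u_0$ would solve $Pu=f$. Thus conclusion 3 of Theorem A fails at all such points. ∎
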